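\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{exam}{Example}

\newcommand{\str}[1]{\mathbb{#1}}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cl}{cl}

\title[Moving names]{Moving names and the complexity of CSPs\\ over free amalgamation classes with functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a P vs.\ NP-complete dichotomy for the Constraint Satisfaction Problems of first-order expansions of homogeneous structures defined by finitely many forbidden cliques. Besides relations, the language may contain partial functions of any arity, arranged in layers. This allows equivalence relations on tuples and further structure on their classes. One special case is precolored edge-coloring with an unbounded palette. The main difficulty is that the input does not determine which tuples are equivalent. We remove this freedom by retractions, and then connect polymorphisms by moving one equivalence class at a time.
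\end{abstract}

\maketitle

\section{Introduction}

Let $\cat F$ be a finite set of cliques, each with a partition of its edges. We write $\Ext(\cat F)$ for the following problem.
\begin{center}\vspace{0.6em}
{\it\parbox{0.85\textwidth}{We are given a graph, together with pairs of edges that must get equal colors and pairs that must get different colors. Can the edges be colored accordingly with natural numbers, so that the color classes of no clique form a member of $\cat F$?}}\vspace{0.6em}
\end{center}
Barsukov, Feller, Hadek and Perinti~\cite{BFHP} proved a complexity dichotomy for edge-coloring with forbidden cliques and a finite palette. There the problem reduces at once to a Constraint Satisfaction Problem (CSP) on the set of colors. In $\Ext(\cat F)$ a solution is an equivalence relation on the edges with no bound on the number of classes, and this reduction is not available.

The problem $\Ext(\cat F)$ is the CSP of a homogeneous structure with a function from pairs of vertices to colors. Our main result treats a general class of structures with functions. A structure is \emph{layered} if its points are arranged in finitely many layers and its partial functions lead upwards. It is \emph{flag-complete} if every gluing of its finite substructures that creates no new clique embeds into it. A \emph{first-order expansion} has finitely many definable relations, among them those that specify the orbit of a tuple. Section~\ref{sec:prelim} gives the precise definitions.

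\begin{theorem}\label{thm:main}
Let $\str M$ be a finitely bounded homogeneous structure that is layered and flag-complete. For every first-order expansion $\str B$ of $\str M$, the problem $\CSP(\str B)$ is in P or NP-complete.
\end{theorem}

The Bodirsky--Pinsker conjecture~\cite{BPP} predicts such a dichotomy for all reducts of finitely bounded homogeneous structures. The closest known cases are equality~\cite{BK}, one equivalence relation~\cite{BW}, the homogeneous graphs~\cite{GraphSAT,BMPP}, unary and monadically stable structures~\cite{BM,Bodor}, the random tournament~\cite{MP}, and a class of homogeneous hypergraphs~\cite{MNP}. Precolored edge-coloring with a finite palette was studied in~\cite{BMP}. Theorem~\ref{thm:main} does not restrict the number or the arities of the relations. It also allows equivalence relations on tuples, whose classes may again carry relations and equivalence relations. On the other hand, the classifications just cited apply to all reducts, and ours applies only to expansions.

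\subsection{The scope of the theorem}

\begin{exam}[\textsc{ForbiddenCliques}]
Take a finite language of relations and partial functions, where each function maps tuples from prescribed layers to a higher layer. Call two points \emph{related} if they occur together in a tuple of a relation or of the graph of a function. Forbid finitely many finite structures, each generated by pairwise related points. The remaining finite structures form a free amalgamation class, and its Fra\"iss\'e limit satisfies the hypotheses of Theorem~\ref{thm:main}. Indeed, if a gluing creates no new clique, then the generators of a forbidden structure would lie in one piece, and hence so would the whole structure. Without functions, we get all finitely bounded free amalgamation classes of relational structures.
\end{exam}

\begin{exam}[\textsc{UnboundedPalette}]
Put vertices in the first layer and colors in the second, and let $c$ be a symmetric partial function from pairs of distinct vertices to colors. Forbid the members of $\cat F$. Let $\str B$ consist of the orbits and the graph of $c$. An orbit prescribes layers, equalities, edges, non-edges and coincidences of colors. After merging equal variables and rejecting direct contradictions, an input of $\CSP(\str B)$ is therefore an input of $\Ext(\cat F)$, and conversely. So $\Ext(\cat F)$ is in P or NP-complete. The same holds if edges also receive labels from a finite set, which $\cat F$ may mention and the input may prescribe.
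\end{exam}

Flag-completeness does not require free amalgamation. It also holds for the random tournament, for nested equivalence relations, and for the generic equivalence relation on $n$-tuples, with the classes added as higher layers. In these cases one fills in missing arcs arbitrarily and missing function values by new points.

\subsection{Names and moves}

Hardness will come from approximate hypergraph coloring~\cite{DRS}, by the criterion of~\cite{BBKO} involving Ol\v s\'ak's identities. In all other cases one algorithm works. It nests singleton tests to a constant depth and calls the algorithm of Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk} at the bottom. For singleton tests on finite domains see~\cite{ZhukUniversal,BodirskyFPT}.

We describe a solution by its restrictions to small sets of variables. These are finite structures, whose points we call \emph{names}. Two variables may share a name in one local solution and not in another. The first half of the correctness proof removes this freedom. It builds on Mar\'oti's retraction argument~\cite{Maroti}, which does not apply in the presence of neutral elements (see~\cite{MMMP}). We eliminate those one at a time and arrive at a finite family of local solutions with fixed names.

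The second half shows that this family has a Siggers operation. We pass from independent arguments of a polymorphism to identified arguments by moving one name at a time. These moves are our version of the cut-homotopies of~\cite{BFHP}. If there is no Siggers operation, then some move changes the projection by which the polymorphism acts. From such a move we construct a new family whose relevant members have one more name in common, and this cannot go on forever.

\subsection{Outlook}

The proof uses that polymorphisms preserve orbits, and we do not obtain the dichotomy for arbitrary reducts. In particular, Theorem~\ref{thm:main} covers the precolored versions of the problems in~\cite{BFHP} but does not imply the theorem proved there. We also do not show that our hardness criterion coincides with the algebraic criterion of~\cite{BPP}. Finally, $(\Q;<)$ is not flag-complete, as a directed $4$-cycle shows, so temporal problems remain outside our scope.

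\subsection{Overview}

Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:algorithm} contains the hardness criterion and the algorithm, and derives Theorem~\ref{thm:main} from Theorem~\ref{thm:correct}. Sections~\ref{sec:names} and~\ref{sec:obstructions} are the two halves of the proof of Theorem~\ref{thm:correct}. Each uses one Ramsey-theoretic proposition, and these are proved in Section~\ref{sec:ramsey}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Structures, charts and atlases}

Let $\str M$ be a countable structure in a finite language of relations and partial functions of positive arity. Substructures are closed under the functions, and $\cl(S)$ is the substructure generated by $S$. We call $\str M$ \emph{layered} if unary predicates partition it into layers $1,\dots,h$ so that every function value lies in a higher layer than each of its arguments. Then $|\cl(S)|$ is bounded in terms of $|S|$. We call $\str M$ \emph{homogeneous} if isomorphisms between finite substructures extend to automorphisms. The \emph{type} of a tuple is its orbit. For layered homogeneous $\str M$ there are finitely many types of each length.

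We call $\str M$ \emph{finitely bounded} if there is a $k$ with the following property. Whenever types are assigned to the subsets of size at most $k$ of a finite set $X$, compatibly with restriction, they are realized by a map $X\to M$, which is unique up to automorphism. This is the usual notion, applied to the relational structure of all orbits of $k$-tuples.

A \emph{first-order expansion} $\str B$ of $\str M$ has domain $M$ and finitely many relations, each a union of orbits, including all orbits of $k$-tuples. By enlarging $k$ we assume that it bounds the arities of $\str B$. The problem $\CSP(\str B)$ asks whether a given finite structure has a homomorphism to $\str B$. It is in NP by finite boundedness. A \emph{polymorphism} is a homomorphism $\str B^n\to\str B$. A \emph{constraint} is a conjunction of atomic formulas of $\str B$. Every type is defined by a constraint.

\begin{definition}
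A \emph{chart} is a structure isomorphic to a finite substructure of $\str M$. An \emph{atlas} is a finite set covered by a collection of charts such that
\begin{itemize}
\item the collection is closed under substructures;
\item any two of its charts intersect in a common substructure;
\item every set of points that lie pairwise in charts lies in a single chart.
\end{itemize}
We call $\str M$ \emph{flag-complete} if every atlas has an injection into $M$ that embeds each of its charts.
\end{definition}

From now on $\str M$ and $\str B$ are as in Theorem~\ref{thm:main}. A subset of an atlas is \emph{closed} if it meets every chart in a substructure. It is then an atlas itself, and we again write $\cl$ for the closure. If two atlases intersect in a common closed subset, their union is an atlas in which both are closed. This is their \emph{free amalgam}.

Let $p\in M$, and let $C$ be a finite substructure that avoids $p$ and all layers below that of $p$. Flag-completeness, applied to the free amalgam of two copies of $\cl(C\cup\{p\})$ over $C$, shows that
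\begin{equation}\label{eq:twin}
\text{some point $p^*\neq p$ has the same type over $C$ as $p$.}
\end{equation}
The admissible sets $C$ form a directed family, so the type of $(p,p^*)$ can be chosen independently of~$C$.

\subsection{Values, families and instances}

A \emph{value} on a set $I$ is a chart whose points, called \emph{names}, are rational numbers, together with a generating tuple indexed by $I$. Its restriction to $J\subseteq I$ is the value generated by the subtuple. Two values of the same type are related by a unique isomorphism. A \emph{slot} of a type is a point up to this identification, and $u(v)$ denotes the name in slot $u$ of $v$. The \emph{ordered type} of a value is its orbit under $\Aut(\Q;<)$. Let $\nu$ bound the number of ordered types on any set of size at most $k$.

A \emph{diagram} is a finite poset of \emph{positions} $a$, each with a set $I_a$ of size at most $k$, such that $I_b\subseteq I_a$ for $b\le a$. A \emph{family} $F$ on a diagram consists of sets $F_a$ and functorial restriction maps $F_a\to F_b$, $v\mapsto v|_b$, for $b\le a$. In a family of values, $F_a$ consists of values on $I_a$. A family is \emph{subdirect} if its sets are nonempty and its restriction maps are onto.

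A \emph{morphism} of families is a collection of maps, one for each position, that commutes with restriction. A \emph{section} is a compatible choice of one element at each position. An \emph{operation} on $F$ is a morphism $F^n\to F$. A morphism $f$ defined on $F^n$ is \emph{idempotent} if $f(v,\dots,v)=v$ for all $v$.

\begin{definition}
An \emph{instance} $A$ is given by a diagram, a constraint at every position, and a prescribed ordered type at some positions, which we call \emph{fixed}. We identify $A$ with the family in which $A_a$ consists of the values $v$ such that, for all $b\le a$, the value $v|_b$ satisfies the constraint at $b$ and has the prescribed ordered type if $b$ is fixed.
\end{definition}

An input $\str X$ of $\CSP(\str B)$ yields an instance $A_{\str X}$ with no fixed positions. Its positions are the subsets of $X$ of size at most $k$, and its constraints list the atomic facts of $\str X$ on these subsets. By finite boundedness, $\str X\to\str B$ if and only if $A_{\str X}$ has a section.

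\subsection{Canonical morphisms}

A family $E$ of values is \emph{invariant} if it is preserved by $\Aut(\Q;<)$. We write $[E_a]$ for the set of ordered types in $E_a$. A morphism $f$ from a product of $n$ invariant families to a family of values is \emph{canonical} if, for all $\gamma_1,\dots,\gamma_n\in\Aut(\Q;<)$, the morphisms $f$ and $f\circ(\gamma_1\times\dots\times\gamma_n)$ differ by an order-preserving bijection between the sets of names in their images. A canonical morphism acts on ordered types. We use the standard canonization lemma of Bodirsky, Pinsker and Tsankov~\cite{BPT} for $(\Q;<)$ in the following form.

\begin{lemma}\label{lem:canon}
Let $E,E'$ be invariant, and let a morphism $f_F\colon F^n\to E'$ be given for every finite subfamily $F\subseteq E$. Then there is a canonical morphism $E^n\to E'$ that agrees on every finite subfamily, up to an order-preserving renaming, with some $f_F\circ(\gamma_1\times\dots\times\gamma_n)$.
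\end{lemma}

For values $v,v'$, let $\Pi(v,v')$ be the set of pairs of slots $(u,u')$ with $u(v)=u'(v')$.

\begin{lemma}\label{lem:pattern}
Let $r$ be a unary canonical morphism on $E$. Suppose that $v,w\in E_a$ have the same ordered type, and that so do $v',w'\in E_{a'}$. If $\Pi(v,v')\subseteq\Pi(w,w')$, then $\Pi(rv,rv')\subseteq\Pi(rw,rw')$.
\end{lemma}

\begin{proof}
Let $u(rv)=u'(rv')$. On values $x$ of the ordered type of $v$, the map $x\mapsto u(rx)$ has an invariant kernel. By the Erd\H os--Rado theorem~\cite{ER}, this kernel is agreement on some set $D$ of slots. Define $D'$ in the same way for $u'$ and $v'$. The names of $v$ in $D$ are the names of $v'$ in $D'$, since otherwise shifting one name slightly would change just one side of the equation. Take $\gamma$ with $\gamma v=w$. Then $\gamma v'$ agrees with $w'$ on $D'$, so $u(rw)=u'(r\gamma v')=u'(rw')$.
\end{proof}

\section{Hardness and the algorithm}\label{sec:algorithm}

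\subsection{The hardness criterion}

Fix an arbitrary linear order on $M$. The \emph{ordered type} of a tuple in $M$ is its type together with the order on its closure. The \emph{Ol\v s\'ak patterns} are
\[
\pi_1(x,y)=(x,x,y,y,y,x),\quad \pi_2(x,y)=(x,y,x,y,x,y),\quad \pi_3(x,y)=(y,x,x,x,y,y).
\]
Their six columns are the nonconstant triples over $\{x,y\}$.

\begin{definition}
We call $\str B$ \emph{Ol\v s\'ak} if for every finite induced substructure $\str S$ of $\str B$ there is a homomorphism $f\colon\str S^6\to\str B$ such that the three tuples $\big(f(\pi_i(x,y))\big)_{x,y\in S}$, $i=1,2,3$, have the same ordered type.
\end{definition}

The next proof follows~\cite[Section~6]{BBKO}.

\begin{proposition}\label{prop:hard}
If $\str B$ is not Ol\v s\'ak, then $\CSP(\str B)$ is NP-hard.
\end{proposition}

\begin{proof}
Let $\str S$ witness the failure, and let $m$ be the number of ordered types of tuples indexed by $S^2$. It is NP-hard to distinguish $2$-colorable $3$-uniform hypergraphs from those that are not $m$-colorable~\cite{DRS}. Given a hypergraph, introduce variables $(v,x,y)$ for all vertices $v$ and $x,y\in S$. For each edge $(v_1,v_2,v_3)$ add a copy of $\str S^6$, and identify its element $\pi_i(x,y)$ with $(v_i,x,y)$. A $2$-coloring gives a homomorphism to $\str B$ that is a projection on every copy. Conversely, given a homomorphism, color $v$ by the ordered type of the image of its variables. By the choice of $\str S$, no edge is monochromatic.
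\end{proof}

\subsection{Good families}

A \emph{Siggers operation} is an operation satisfying $f(x,y,z,x)=f(y,x,y,z)$. Let $\cat V$ be the variety generated by all algebras of size at most $\nu$ with one idempotent Siggers operation. Its finitely generated algebras are finite. A \emph{$\cat V$-family} is a family of finite, possibly empty, algebras from $\cat V$ whose restriction maps are homomorphisms. By the theorem of Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk}, one can decide in polynomial time whether a $\cat V$-family with algebras of bounded size has a section.

A \emph{block} of $v\in F_a$ is a subfamily $W\subseteq F$ with $W_b=\{v|_b\}$ for all $b\le a$.

\begin{definition}
Let $F$ be a finite family and $n\ge1$.
\begin{itemize}
\item $F$ is \emph{$(0,n)$-good} if every $\cat V$-family with algebras of size at most $n$ that receives a morphism from $F$ has a section.
\item $F$ is \emph{$(j+1,n)$-saturated} if its sets are nonempty and each element has a $(j,n)$-good block.
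\item $F$ is \emph{$(j+1,n)$-good} if it has a $(j+1,n)$-saturated subfamily.
\end{itemize}
An arbitrary family is \emph{$j$-good} if it has a finite $(j,n)$-good subfamily for every $n$.
\end{definition}

The sets of a good family are nonempty, so saturated families are subdirect. A finite union of $(j,n)$-saturated subfamilies is $(j,n)$-saturated.

\begin{lemma}\label{lem:closure}
The following statements hold for good families and likewise for saturated ones.
\begin{enumerate}[label=(\roman*)]
\item The image of a $(j,n)$-good family under a morphism is $(j,n)$-good.
\item If $F$ is $(j,n)$-good, there is an $n'$ such that $F\times F'$ is $(j,n)$-good for all $(j,n')$-good $F'$.
\item For every monotone map $\mu$ between diagrams and every $n$, there is an $n'$ such that the pullback $(F_{\mu(c)})_c$ of a $(j,n')$-good family $F$ is $(j,n)$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
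Images, products and pullbacks of blocks are blocks, so by induction it suffices to treat $j=0$. Item (i) is clear. For (ii), consider a morphism from $F\times F'$ to a $\cat V$-family $S$. Let $S'_a$ be the algebra of morphisms from $F$ to $S$ over the positions $b\le a$. Then $S'$ is a $\cat V$-family of size bounded in terms of $F$ and $n$, and $F'$ maps to it. A section of $S'$ is a morphism $F\to S$, so $S$ has a section. For (iii), suppose the pullback maps to $S$, and let $S'_a$ be the algebra of sections of $S$ over $\{c:\mu(c)\le a\}$. Then $F$ maps to $S'$, and a section of $S'$ gives a section of $S$.
\end{proof}

\begin{lemma}\label{lem:test}
For every $j$ there is a polynomial-time test that accepts $\str X$ if $A_{\str X}$ has a section, and accepts only if $A_{\str X}$ is $j$-good.
\end{lemma}

\begin{proof}
We define the test for every family $E$ of values that is preserved by all permutations of $\Q$ fixing a set $C$ of bounded size pointwise. Such a family is described by boundedly many orbits at each position. For $A_{\str X}$ we take $C=\emptyset$.

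For $j=0$, let $\bar E$ be the family of orbits of $E$ under the pointwise stabilizer of $C$ in $\Aut(\Q;<)$. Accept if the family of free $\cat V$-algebras over the sets $\bar E_a$ has a section. Suppose it does, and that $E$ maps to a $\cat V$-family $S$. By Ramsey's theorem and compactness, some morphism $E\to S$ factors through $\bar E$. It extends to the free algebras, so $S$ has a section. For given $n$ there are finitely many $S$ to consider, so by compactness a finite subfamily of $E$ is $(0,n)$-good.

For $j+1$, take a representative $v\in E_a$ of each orbit, add its names to $C$, and run test $j$ on the largest block of $v$. If it rejects, delete the orbit of $v$ and all values that restrict to it. Repeat until nothing changes, and accept if no set has become empty. A section is never deleted. If the test accepts, choose a finite $(j,n)$-good block for each remaining representative. Let $Z\supseteq C$ be a finite set large enough to hold the names of any one of these blocks in addition to $C$. By permuting names, we see that the remaining values with names in $Z$ form a $(j+1,n)$-saturated family.
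\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

An instance $A$ has \emph{rank at most $d$} if there is a canonical morphism $r\colon A\to A$ whose image has at most $d$ ordered types at every position.

\begin{theorem}\label{thm:correct}
Let $\str B$ be Ol\v s\'ak and $d\ge1$. Every $(d+1)$-good instance of rank at most $d$ has a section.
\end{theorem}

If $\str B$ is not Ol\v s\'ak, then $\CSP(\str B)$ is NP-complete by Proposition~\ref{prop:hard}. Otherwise, note that the identity shows that every instance has rank at most $\nu$. So the test of Lemma~\ref{lem:test} with $j=\nu+1$ decides $\CSP(\str B)$. This proves Theorem~\ref{thm:main}.

It remains to prove Theorem~\ref{thm:correct}. For the rest of the paper we assume that $\str B$ is Ol\v s\'ak.

\section{Finitely many names suffice}\label{sec:names}

We show that a counterexample to Theorem~\ref{thm:correct} gives a finite object of the following kind.

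\begin{definition}\label{def:obstruction}
Consider a diagram with constraints, and let $R$ be the corresponding instance with no fixed positions. An \emph{obstruction} is a finite subdirect family $T\subseteq R$ with these properties.
\begin{enumerate}[label=(T\arabic*)]
\item Every name generates the same chart in all values of $T$ that contain it.
\item There are maps $\rho_a\colon R_a\to T_a$ that depend only on the ordered type and fix $T_a$ pointwise, such that $\rho\circ f$ is a morphism for every idempotent morphism $f\colon T^n\to R$.
\item $T$ has no idempotent Siggers operation.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:reduction}
If Theorem~\ref{thm:correct} fails, then there is an obstruction.
\end{proposition}

The proof takes up this section. It uses the following product of values, which is constructed in Section~\ref{sec:ramsey}.

\begin{proposition}\label{prop:product}
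There is a binary operation $g$ on values that commutes with restriction and preserves constraints, with the following property. If $v,w$ have the same type, and so do $v',w'$, then $g(v,w)$ has the ordered type of $v$, and
\[
\Pi\big(g(v,w),g(v',w')\big)\subseteq\Pi(v,v')\cap\Pi(w,w').
\]
\end{proposition}

\subsection{A minimal counterexample}

Take the least $d$ for which Theorem~\ref{thm:correct} fails, a counterexample $A$, and a morphism $r$ witnessing its rank. Let $E$ be the invariant family of the ordered types in the image of $r$. Choose $A$ and $r$ so that $\sum_a|[E_a]|$ is minimal. Then
\begin{equation}\label{eq:core}
\text{every canonical morphism $E\to E$ permutes each set $[E_a]$,}
\end{equation}
as otherwise we could compose it with $r$. Replacing $r$ by a power, we assume that it fixes the ordered types of $E$.

Let $\Lambda_a$ consist of the values whose ordered type occurs at $a$ in a $(d+1,n)$-saturated subfamily of $A$ for every $n$. For large $n$, all such subfamilies lie in $\Lambda$. By Lemma~\ref{lem:closure}, the family $\Lambda$ is preserved by all canonical operations on $A$. Put $\Gamma=\Lambda\cap E$. By taking unions and applying $r$, we find for every $n$ a $(d+1,n)$-saturated subfamily of $\Gamma$ in which all ordered types of $\Gamma$ occur. Moreover,
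\begin{equation}\label{eq:two}
|[E_a]|>1\quad\text{implies}\quad|[\Gamma_a]|>1.
\end{equation}
Otherwise we fix $a$ to the only ordered type in $[\Gamma_a]$. The new instance contains $\Gamma$ and is preserved by $r$, so it is a smaller counterexample.

The operation $g$ of Proposition~\ref{prop:product} preserves $A$. By Lemma~\ref{lem:canon} we may take it to be canonical on $A$, keeping its properties. Then $f=r\circ g$ acts idempotently on each $[E_a]$. We apply a standard iteration (see~\cite{Brady}). For a binary operation $f$, let $f^*(x,y)=f(x,f(x,\dots f(x,y)\dots))$, iterated so often that each map $f^*(t,\cdot)$ on ordered types equals its own square. Put
\[
f_1=f^*,\qquad f_2(x,y)=f_1(x,f_1(y,x)),\qquad s=f_2^*.
\]
On ordered types, $z=f_2(x,y)$ satisfies $f_1(x,z)=z$ and hence $f_2(z,x)=z$. Therefore the canonical operation $s$ satisfies, on each $[E_a]$,
\begin{equation}\label{eq:partial}
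s(x,s(x,y))=s(x,y)=s(s(x,y),x).
\end{equation}

\subsection{Retractions}

Our next aim is to show that $s$ acts on the ordered types of $\Gamma$ as the first projection. The induction hypothesis enters through the following version of Mar\'oti's argument~\cite{Maroti}. For $\Delta\subseteq[E_a]$, let $E^\Delta$ be the largest subfamily of $E$ whose ordered types at $a$ lie in $\Delta$.

\begin{lemma}\label{lem:maroti}
Let $d\ge2$, $\Delta\subseteq[E_a]$ and $\delta\in\Delta\cap[\Gamma_a]$. Let $E'\subseteq E$ be invariant, and let $h\colon E'\times E^\Delta\to E^\Delta$ be a canonical morphism such that every map $h(t,\cdot)$ attains fewer than $d$ ordered types. Then there is a canonical morphism $p\colon E'\to E$ such that $p(t)$ lies in the image of $h(t,\cdot)$ for all ordered types $t$. For $t\in[E'_a]$ we have $p(t)=h(t,\cdot)^m(\delta)$ for some $m\ge1$.
\end{lemma}

\begin{proof}
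By Lemma~\ref{lem:canon} it suffices to find such a morphism, not necessarily canonical, on a finite subfamily $F\subseteq E'$. Consider the diagram of pairs $(b,v)$ with $v\in F_b$, ordered by restriction. For $\tau\colon F_a\to\Delta$, let $A^\tau$ be the pullback of $A$ to this diagram, with each position $(a,v)$ fixed to $\tau(v)$. Put $\tau_i(v)=h(v,\cdot)^i(\delta)$.

The maps $e_{(b,v)}(x)=h(v,rx)$ form a canonical morphism $e\colon A^{\tau_i}\to A^{\tau_{i+1}}$. The instance $A^{\tau_0}$ contains the pullbacks of blocks of values of ordered type $\delta$, so it is $d$-good by Lemma~\ref{lem:closure}. Hence all $A^{\tau_i}$ are $d$-good. Choose $i$ and $m\geq1$ with $\tau_{i+m}=\tau_i$. Then $e^m$ shows that $A^{\tau_i}$ has rank at most $d-1$. By the choice of $d$ it has a section. The image of this section under $e$ is the required morphism $F\to E$.
\end{proof}

\begin{lemma}\label{lem:trivial}
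For all positions $a$ and all $t,\delta\in[\Gamma_a]$ we have $s(t,\delta)=t$.
\end{lemma}

\begin{proof}
We may assume $d\ge2$. Call $\omega\in[E_a]$ \emph{neutral} if $s(\omega,\cdot)$ is the identity on $[E_a]$. In that case $s(x,y)=\omega$ implies $x=s(\omega,x)=\omega$ by~\eqref{eq:partial}. In particular there is at most one neutral type at $a$. Call $a$ \emph{critical} if $|[E_a]|=d$ and it has a neutral type. We first show that no position is critical.

For a set $P$ of critical positions, let $E(P)$ be the largest subfamily of $E$ with no neutral type at any critical position outside $P$. We construct canonical morphisms $q_P\colon E(P)\to E(\emptyset)$ by induction on $P$, starting with the identity. Let $a\notin P$ be critical, and let $\Delta$ be the set of non-neutral types at $a$. It meets $[\Gamma_a]$ by~\eqref{eq:two}. Since $s(x,y)$ is neutral only if both $x$ and $y$ are, we can define
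\[
h=q_P\circ s\colon E(P\cup\{a\})\times E^\Delta\to E(\emptyset)\subseteq E^\Delta.
\]
At a critical position, $h(t,\cdot)$ omits the neutral type. At any other position with $d$ types, $s(t,\cdot)$ equals its square and is not the identity, so it is not onto. Thus Lemma~\ref{lem:maroti} applies and gives $q_{P\cup\{a\}}$. In the end we obtain a canonical morphism $E\to E(\emptyset)$. By~\eqref{eq:core} there are no critical positions.

Now Lemma~\ref{lem:maroti} applies with $h=s$, $E'=E$, $\Delta=[E_a]$ and any $\delta\in[\Gamma_a]$. It gives a canonical morphism $E\to E$ that acts at $a$ as $s(\cdot,\delta)$. By~\eqref{eq:core}, the map $s(\cdot,\delta)$ is injective. For $t,\delta\in[\Gamma_a]$, the type $\delta'=s(t,\delta)$ lies in $[\Gamma_a]$ and satisfies $s(t,\delta')=\delta'=s(\delta',\delta')$. Hence $t=\delta'$.
\end{proof}

\subsection{Naming the slots}

Consider the triples $(a,t,u)$ where $t\in[\Gamma_a]$ and $u$ is a slot of $t$. Link $(a,t,u)$ to $(b,t|_b,u)$ whenever $b\le a$ and $u$ belongs to the restriction. The connected components of this graph will be the names of our obstruction.

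\begin{lemma}\label{lem:transport}
There is a power $e$ of $r$ with the following property. Let $(a,t,u)$ and $(a',t',u')$ lie in one component. Let $F\subseteq\Gamma$ be a subdirect family in which all values at $a$ and $a'$ have ordered types $t$ and $t'$, respectively. Then for every $w\in F_a$ there is a $w'\in F_{a'}$ with $u(ew)=u'(ew')$.
\end{lemma}

\begin{proof}
Take a path of triples $(a_i,t_i,u_i)$ between the given ones. Along it choose values $v_i$ of ordered type $t_i$, and values $w_i\in F_{a_i}$ starting with $w$, so that consecutive values are related by restriction. This is possible because $\Q$ is dense and $F$ is subdirect. By Lemma~\ref{lem:trivial}, $s(v_i,w_i)$ has ordered type $t_i$. So the name $u_i(s(v_i,w_i))$ does not depend on $i$. Writing $v,w$ and $v',w'$ for the values at the two ends, we get
\[
(u,u')\in\Pi\big(s(v,w),s(v',w')\big).
\]

Now $s(x,y)$ is a term in $r\circ g$ in which $y$ occurs. Every subterm has ordered type $t$ at $(v,w)$ and $t'$ at $(v',w')$. We claim that a subterm $\theta$ with an occurrence of $y$ at depth $m$ satisfies
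\[
\Pi\big(\theta(v,w),\theta(v',w')\big)\subseteq\Pi(r^mw,r^mw').
\]
This is trivial for $m=0$. In the induction step, applying $g$ can only shrink the left side, by Proposition~\ref{prop:product}. Applying $r$ to both sides then preserves the inclusion, by Lemma~\ref{lem:pattern}. The case $\theta=s$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Different slots of one $t\in[\Gamma_a]$ lie in different components. Indeed, some value $w$ of ordered type $t$ has a $(d,1)$-good block in $\Gamma$. As $d\ge1$, this block contains a subdirect family $F$, and $F_a=\{w\}$. If $(a,t,u)$ and $(a,t,u')$ lie in one component, Lemma~\ref{lem:transport} gives $u(ew)=u'(ew)$, so $u=u'$.

Next take any finite subdirect $F\subseteq\Gamma$. To a slot $u$ at a fixed position $a$ assign the number $\min\{u(ew):w\in F_a\}$. By Lemma~\ref{lem:transport}, this number depends only on the component. At each fixed position it increases strictly along the prescribed order of the slots. We can therefore assign distinct rationals to all components so that the prescribed orders are respected.

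For $t\in[\Gamma_a]$, take the value of the same type in which every slot carries the rational of its component. These values form a finite family $T'\subseteq A$. It satisfies (T1), because a path of links transports the closure of a slot along with the slot. We have a morphism $\Gamma\to T'$ that is onto and depends only on ordered types. By Lemma~\ref{lem:closure}(i), $T'$ is $(d+1,n)$-saturated for all $n$, and so $T'\subseteq\Lambda$.

A suitable power $\rho$ of the composite $\Lambda\xrightarrow{r}\Gamma\to T'$ is a retraction onto a subfamily $T\subseteq T'$. This subfamily is again $(d+1,n)$-saturated for all $n$. Extend $\rho$ arbitrarily to the ordered types outside $\Lambda$. Let $f\colon T^m\to R$ be idempotent, where $R$ is $A$ without its fixed types. Since $T$ has a single value at each fixed position, $f$ maps into $A$. By Lemma~\ref{lem:closure} it maps into $\Lambda$, which proves (T2).

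Finally, $|T_a|\le\nu$ for all $a$. An idempotent Siggers operation would thus make $T$ a $\cat V$-family. As $T$ is $0$-good, it would have a section, and so would $A$. This proves (T3).
\end{proof}

\section{There are no obstructions}\label{sec:obstructions}

Together with Proposition~\ref{prop:reduction}, the following theorem proves Theorem~\ref{thm:correct}.

\begin{theorem}\label{thm:none}
There is no obstruction.
\end{theorem}

\subsection{Naked sets and centers}

Let $T$ be an obstruction. Its idempotent operations turn the sets $T_a$ into finite idempotent algebras with no common Siggers term. By~\cite{BJ,Siggers,KMM}, one of them has a \emph{naked set}. That is, there are a position $a_0$ and disjoint nonempty sets $S_0,S_1\subseteq T_{a_0}$ such that every idempotent operation preserves $S_0\cup S_1$ and acts on the two classes $S_0,S_1$ as a projection. We fix a naked set and call the coordinate of this projection the \emph{dictator} of the operation.

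A position $a$ is \emph{big} if $|T_a|>1$. There are big positions, and by subdirectness they form an upward closed set. We say that $T$ is \emph{centered} at a chart $\kappa$ if every value at a big position has $\kappa$ as a substructure.

\begin{lemma}\label{lem:sensitive}
Let $T$ be an obstruction centered at $\kappa$. There are a name $z\notin\kappa$ and idempotent binary operations $h,h'$ on $T$, with dictators $1$ and $2$ respectively, such that $h(x,y)=h'(x,y)$ whenever $x$ does not contain $z$.
\end{lemma}

\begin{lemma}\label{lem:grow}
If some obstruction is centered at $\kappa$, then some obstruction is centered at a strictly larger chart.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:none}]
Every obstruction is centered at the empty chart. The number of names in a value is bounded, so Lemma~\ref{lem:grow} cannot be applied indefinitely.
\end{proof}

\subsection{Moving names}

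Let $Z$ be a linearly ordered set in which every element has a rational \emph{weight}. We also consider values with names in $Z$. An \emph{input} is a tuple $\bar v=(v^1,\dots,v^n)$ of such values, on a common set $I$, whose substructures form an atlas. A set $J\subseteq I$ is \emph{admissible} for $\bar v$ if, for all $i,j$, every name of $v^j|_J$ that lies in $v^i$ lies in $v^i|_J$. Then $\bar v|_J$ is an input, and its atlas is closed in that of $\bar v$.

A tuple $\bar p$ of points of an atlas is \emph{loose} if its entries have the same type, and each entry lies in a unique maximal chart of $\cl(\bar p)$, which contains no different entry. The next proposition is proved in Section~\ref{sec:ramsey}.

\begin{proposition}\label{prop:olsak}
For finite $Z$, one can assign to every $6$-ary input $\bar v$ a value $o(\bar v)$ with rational names so that the following hold.
\begin{enumerate}[label=(O\arabic*)]
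\item The map $o$ preserves constraints and commutes with admissible restrictions.
\item Suppose that all $v^i$ have the same type, and that $\bar p=(u(v^1),\dots,u(v^6))$ is loose with entries of equal weight. Then the name $u(o(\bar v))$ depends only on $\bar p$ and the atlas $\cl(\bar p)$. Of two such names, the one coming from a smaller weight is smaller.
\item For every binary input $(x,y)$, the three values $o(\pi_i(x,y))$ have the same ordered type.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:sensitive}]
Let $N$ be the set of names of $T$ outside $\kappa$, and put
\[
Z=\kappa\cup\big(N\times\{1,\dots,6,\mathsf x,\mathsf y\}\big).
\]
Order $Z$ arbitrarily, and let the weight of an element be the name it comes from.

Fix an Ol\v s\'ak pattern, viewed as a map $\pi\colon\{1,\dots,6\}\to\{\mathsf x,\mathsf y\}$. List the pairs $(j,z)\in\{1,\dots,6\}\times N$ by increasing $j$, and for each $j$ from the highest layer of $z$ to the lowest. At \emph{stage} $i$ we define renamings $\varepsilon_1,\dots,\varepsilon_6$ that fix $\kappa$ and satisfy
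\[
\varepsilon_j(z)=\begin{cases}(z,\pi(j))&\text{if $(j,z)$ is among the first $i$ pairs,}\\ (z,j)&\text{otherwise.}\end{cases}
\]
For a big position $a$ and $x,y\in T_a$, let $v^j$ be $\varepsilon_j(x)$ or $\varepsilon_j(y)$ according to $\pi(j)$.

Fully moved copies with the same letter coincide. At most one copy is partly moved. It meets the earlier copies of its letter in $\kappa$ together with the names already moved, and this is a substructure because functions lead upwards. All other intersections equal $\kappa$. So $\bar v$ is an iterated free amalgam and hence an input. For $b\le a$, the values $x|_b$ and $y|_b$ are equal or both contain $\kappa$. Thus $I_b$ is admissible.

Suppose that $x|_b=y|_b$, and let $z$ be a name of this value. The tuple $(\varepsilon_j(z))_j$ has closure $\bigcup_j\varepsilon_j(\cl(z))$ and is loose. By (O2) and (T1), the corresponding name $\hat z$ of $o(\bar v)$ depends only on $z$ and increases with $z$. Choose $\gamma\in\Aut(\Q;<)$ with $\gamma(\hat z)=z$ for all such $z$. Define $f_i(x,y)=\gamma\, o(\bar v)$ at big positions, and $f_i(x,x)=x$ at the others. By (O1), this is an idempotent morphism $T^2\to R$. Hence $h^\pi_i=\rho\circ f_i$ is an idempotent operation on $T$. At big positions it depends only on the ordered type of $o(\bar v)$.

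At stage $0$ the six copies share only $\kappa$. The same construction then applies to six arbitrary values and gives a $6$-ary idempotent operation, whose three Ol\v s\'ak minors are the operations $h_0^\pi$. No column of the patterns is constant, so these three operations do not all have the same dictator. At the last stage the three operations coincide, by (O3). So for some $\pi$ and $i$, the dictators of $h^\pi_{i-1}$ and $h^\pi_i$ differ.

Let $(j,z)$ be the $i$th pair. The inputs at these two stages are identical whenever the argument $\pi(j)$ does not contain $z$. Exchanging the two arguments and the two operations if necessary, we obtain $h$ and $h'$.
\end{proof}

\subsection{Enlarging the center}

\begin{proof}[Proof of Lemma~\ref{lem:grow}]
Let $T$ be centered at $\kappa$, and take $z,h,h'$ from Lemma~\ref{lem:sensitive}. Consider the diagram of pairs $(a,w)$ with $w\in T_a^3$, ordered by restriction, with the constraints pulled back. On it define
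\[
H_{(a,w)}=\{f(w): f\text{ is an idempotent ternary operation on }T\}.
\]
The sections of $H$ are exactly the idempotent ternary operations on $T$, and $h,h'$ act on $H$.

Choose $t_0\in S_0$ and $t_1\in S_1$. For $i=1,2,3$ let $c_i=(a_0,w^i)$, where $w^i$ has $t_1$ in coordinate $i$ and $t_0$ elsewhere. A section lies in $S_1$ at exactly one $c_i$, given by its dictator, and in $S_0$ at the other two. Call a unary operation \emph{faithful} if it preserves $S_0$ and $S_1$ at $c_1,c_2,c_3$. Take a faithful unary operation $e$ on $H$ with the smallest possible image $H'$. Passing to a power, we assume that $e$ is a retraction onto $H'$. Every faithful unary operation on $H'$ is then bijective, and every value of $H'$ lies on a section of $H'$. Let $\sigma_1,\sigma_2,\sigma_3$ be the images under $e$ of the three projections.

\smallskip
\emph{Every value of $H'$ at a big position contains $z$.}
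For a section $\tau$ of $H'$, the operation $eh(\cdot,\tau)$ is faithful. So for all $c$ and $y\in H'_c$, the map $\beta_y=eh(\cdot,y)$ permutes $H'_c$. Choose $m\ge1$ such that all $\beta_y^m$ are the identity. Given a section $\sigma$ of $H'$, put
\[
p_c(y)=\beta_y^{m-1}\big(eh'(\sigma(c),y)\big).
\]
This is an operation on $H'$, since it is composed of operations and a section. It is faithful because $h'$ has dictator $2$ and $h$ has dictator $1$. So it is bijective. If $\sigma(c)$ does not contain $z$, then $p_c(y)=\beta_y^m(\sigma(c))=\sigma(c)$ for all $y$, and hence $|H'_c|=1$.

\smallskip
For a value $v$ at a big position of $H'$, let $\kappa(v)$ be the substructure generated by $\kappa\cup\{z\}$. It does not change under restriction to another big position.

\smallskip
\emph{Along a section $\sigma$ of $H'$, the chart $\kappa(\sigma(c))$ is the same at all big positions.}
Let $i$ be the dictator of $\sigma$, and put $\lambda=\kappa(\sigma(c_i))$. Split the big positions into the set $P$ where $\kappa(\sigma(c))=\lambda$ and the remaining set $Q$. No position of $P$ is comparable to one of $Q$. So overwriting all values on $P$ by those of $\sigma$ is an operation on $H'$, and the same is true for $Q$. If some $c_j$ lay in $Q$, then overwriting $\sigma_j$ on $P$ would give a section that lies in $S_1$ at both $c_i$ and $c_j$. Thus $c_1,c_2,c_3\in P$. Overwriting on $Q$ is therefore faithful, hence bijective, and so $Q$ is empty.

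\smallskip
Any two of $\sigma_1,\sigma_2,\sigma_3$ agree at one of the positions $c_l$. They therefore share one chart $\kappa^*\supsetneq\kappa$. Let $T^*$ be obtained from $H'$ by deleting, at big positions, the values $v$ with $\kappa(v)\neq\kappa^*$. Replacing each deleted value by the value of $\sigma_1$ is a retraction $e'\colon H'\to T^*$. So every value of $T^*$ lies on a section, and $T^*$ is subdirect. It is centered at $\kappa^*$ and inherits (T1).

For (T2), let $f$ be an idempotent morphism on $(T^*)^n$ that respects the constraints. Applied to $n$ sections, it gives an idempotent morphism $T^3\to R$, which $\rho$ turns into a section of $H$. Hence $\rho\circ f$ is a morphism into $H$. The maps $e'e\rho$, extended arbitrarily to the ordered types where they are undefined, witness (T2).

For (T3), an idempotent operation $f$ on $T^*$ induces an idempotent operation on $\{1,2,3\}$, which sends $(i_1,\dots,i_n)$ to the dictator of $f(\sigma_{i_1},\dots,\sigma_{i_n})$. The value $\sigma_i(c_l)$ depends only on whether $i=l$. So the induced operation preserves every equivalence relation on $\{1,2,3\}$, and an idempotent operation with this property is a projection. Thus $f$ is not a Siggers operation.
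\end{proof}

\section{Tools from Ramsey theory}\label{sec:ramsey}

It remains to prove Propositions~\ref{prop:product} and~\ref{prop:olsak}. We use a theorem of Evans, Hubi\v cka and Ne\v set\v ril.

\begin{theorem}[{\cite[Theorem~1.3]{EHN}}]\label{thm:EHN}
Let $\cat K$ be a free amalgamation class of finite structures with relations and partial functions. Then the class of all linearly ordered members of $\cat K$ is Ramsey.
\end{theorem}

We view an atlas as a structure with the functions of its charts and with one relation for each type of injective tuples. This relation holds on the tuples that lie in a chart and have that type. Substructures are then the closed subsets, and Theorem~\ref{thm:EHN} applies to the class of atlases.

\subsection{Schemes and supports}

\begin{definition}
An $n$-ary \emph{scheme} $\phi$ assigns to every linearly ordered atlas $U$ a map $\phi_U\colon U^n\to M$ such that the following hold.
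\begin{enumerate}[label=(S\arabic*)]
\item If each of $n$ tuples lies in a chart and satisfies a given constraint, then their componentwise image under $\phi_U$ satisfies it too.
\item If $\iota$ is an order-preserving isomorphism from $U$ onto a closed subset of $P$, then $\phi_U$ and $\phi_P\circ\iota$ have the same ordered type, as tuples indexed by $U^n$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:scheme}
Let a homomorphism $f_S\colon\str S^n\to\str B$ be given for every finite induced substructure $\str S$ of $\str B$. Then there is a scheme in which every $\phi_U$ has the form $f_S\circ\iota$, where $\iota\colon U\to S$ is injective and embeds each chart.
\end{lemma}

\begin{proof}
Fix an ordered atlas $U$. Embed a large ordered atlas into $\str M$ by flag-completeness, let $S$ be its image, and color its closed subsets by the ordered type of $f_S$ on them. By repeated use of Theorem~\ref{thm:EHN}, the large atlas can be chosen to contain a closed copy of $U$ in which isomorphic closed subsets have the same color. K\H onig's lemma, applied along a chain of ordered atlases into which all others embed, gives the scheme.
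\end{proof}

Since $\str B$ is Ol\v s\'ak, there is a $6$-ary \emph{Ol\v s\'ak scheme}: one in which the three tuples $(\phi_U(\pi_i(x,y)))_{x,y\in U}$ always have the same ordered type.

Fix a scheme $\phi$, a linear order $Z$ and an atlas $U$ on a subset of $Z$. Consider an ordered atlas $P$ with a weakly monotone labeling $P\to Z$. A \emph{lift} of $U$ is an isomorphism $\ell$ from $U$ onto a closed subset of $P$ such that $\ell(z)$ has label $z$. An \emph{output} $\omega$ of $U$ is a term of $\str M$ applied to points $\phi(\bar p)$ with $\bar p\in U^n$, provided it is defined. On a lift $\ell$ it takes a value $\omega(\ell)\in M$, computed with $\phi_P$. A closed set $D\subseteq U$ \emph{supports} $\omega$ if $\omega(\ell)=\omega(\ell')$ for all lifts $\ell,\ell'$ into a common atlas that agree on $D$.

\begin{lemma}\label{lem:support}
\begin{enumerate}[label=(\roman*)]
\item If $\omega(\ell)$ equals an output of a closed set $Q\subseteq P$, then $\ell^{-1}(Q)$ supports $\omega$.
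\item Every output has a least support. It is unchanged if $U$ is replaced by an atlas in which $U$ is closed.
\item If $\bar p$ is loose, the least support of $\phi(\bar p)$ contains an entry of $\bar p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call two lifts $\ell,\ell'$ a \emph{standard pair over $D$} if their union is closed and is their free amalgam over $D$, and if $\ell(z)<\ell'(z)$ for $z\notin D$. Suppose $\omega$ takes equal values on one standard pair over $D$. By (S2) it then does so on all of them. In this case $D$ supports $\omega$. Indeed, given two lifts that agree on $D$, attach a third lift freely over $D$, with each new point after all old points of the same label. It forms a standard pair with each of the two.

(i) Amalgamate $P$ freely with a copy of itself over $Q$, placing each new point immediately after its original. The copy $\ell'$ of $\ell$ satisfies $\omega(\ell')=\omega(\ell)$, as both equal the same output of $Q$. The two lifts are a standard pair over $\ell^{-1}(Q)$.

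(ii) Let $D_1$ and $D_2$ be supports. Starting from a lift $\ell$, freely attach a lift $\ell_1$ over $\ell(D_1)$, and then a lift $\ell_2$ over $\ell_1(D_2)$. Then $\omega(\ell_2)=\omega(\ell)$, and these two lifts meet in $D_1\cap D_2$. By (i), this intersection is a support. For the second claim, note that $U$ itself is a support, and that a standard pair of the larger atlas over $D\subseteq U$ restricts to a standard pair of $U$.

(iii) We may assume $U=\cl(\bar p)$. The entries of $\bar p$ are then the points in the lowest layer of $U$. For each entry $p$, let $C_p$ be its maximal chart. Use~\eqref{eq:twin} to attach, freely along $C_p$, a chart with a point $p^*\ne p$ of the same type as $p$ over $C_p\setminus\{p\}$. Do this so that all pairs $(p,p^*)$ have the same type, and give the new points the label $p$. Replacing each $p$ by $p^*$ gives a second lift of $U$. If the least support contained no entry, we would have $\phi(\bar p)=\phi(\bar p^*)$. But by (S1), this pair has the type of $(p,p^*)$.
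\end{proof}

\subsection{Names for outputs}\label{sec:outputnames}

Let $Z$ be countable, with rational weights. Consider outputs $\omega,\omega'$ of two atlases on subsets of $Z$, whose least supports are the same atlas $D$. We compare them by comparing $\omega(\ell)$ and $\omega'(\ell')$ in $M$, for lifts that agree on $D$. The result does not depend on the lifts, since any two choices can be freely amalgamated over $D$, where the corresponding values become equal. Amalgamating three lifts shows that the comparison is a linear quasi-order.

Define the \emph{name} of an output to be its least support $D$ together with its class in this quasi-order. The weight of a nonempty $D$ is the weight of the first point in its lowest layer. Order the supports by weight, breaking ties arbitrarily and putting the empty support first. Order the names first by support and then by class, and embed this countable order into $\Q$.

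For an $n$-ary input $\bar v$, let $\phi[\bar v]$ be the chart generated by the componentwise image of $\bar v$, with every point replaced by its name. Distinct points get distinct names, so this is a value. By (S1), (S2) and Lemma~\ref{lem:support}(ii), the assignment preserves constraints and commutes with admissible restrictions. If all $v^i$ have the same type, then by (S1) slot $u$ of $\phi[\bar v]$ carries the name of $\phi(u(v^1),\dots,u(v^n))$.

\begin{proof}[Proof of Proposition~\ref{prop:olsak}]
Put $o(\bar v)=\phi[\bar v]$ for an Ol\v s\'ak scheme $\phi$. We have just seen (O1). In (O2), the least support of $\phi(\bar p)$ lies in $\cl(\bar p)$ and contains an entry, by Lemma~\ref{lem:support}. So its weight is that of the entries. For (O3), the three patterns produce the same ordered type on every ordered atlas. Hence corresponding points of the three values have the same least supports and compare in the same way.
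\end{proof}

\subsection{An injective polymorphism}

\begin{lemma}\label{lem:injective}
Some binary polymorphism of $\str B$ is injective on $O^2$ for every orbit $O$ of points.
\end{lemma}

\begin{proof}
Fix an orbit $O$. A binary map $f$ \emph{remembers} coordinate $i$ at $\alpha\in O^2$ if, for $\beta\in O^2$, the equation $f(\alpha)=f(\beta)$ implies $\alpha_i=\beta_i$. It is \emph{regular on $O$} if it remembers some coordinate at every point of $O^2$. For $p\in O$, put $\kappa_p=\cl(p)\setminus\{p\}$. A \emph{sibling} of $p$ is a point $p'\neq p$ of the same type over $\kappa_p$. As there are finitely many types of each length, it suffices to construct polymorphisms with these properties on finite substructures.

\smallskip
\emph{Step 1. For siblings $p,p'$ and siblings $q,q'$ in $O$, some polymorphism that is regular on $O$ remembers $1$ at $(p',q')$ and $2$ at $(p,q)$.}

Let $\phi$ be an Ol\v s\'ak scheme. Let $K_m$ be the free amalgam of $m$ copies of $\cl(p)$ over $\kappa_p$. Order it with $\kappa_p$ first, in a fixed way, followed by the copies $c_1<\dots<c_m$ of $p$. By Lemma~\ref{lem:support}(iii), the least support of $\phi(c_1,\dots,c_6)$ contains some $c_i$. The three outputs $\phi(\pi_l(c_1,c_2))$ have the same least support, and it contains some $c\in\{c_1,c_2\}$. Choose $l$ so that the set $J$ of coordinates where $\pi_l(c_1,c_2)$ equals $c$ does not contain $i$.

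Let $S$ be a finite substructure of $\str M$ containing the four points, and take six copies $e_j(S)$. Freely amalgamate those with $j\notin J$ over $\cl(p)$ and those with $j\in J$ over $\cl(q)$. Then freely amalgamate the two groups over $\kappa_p\cong\kappa_q$. For $x,y\in S$, let $\bar e(x,y)$ have entry $e_j(x)$ for $j\notin J$ and $e_j(y)$ for $j\in J$. The closures of $\bar e(p',q')$ and $\bar e(p,q)$ meet only in $\kappa_p$. So we can order the atlas to make these two tuples copies of $(c_1,\dots,c_6)$ in $K_6$ and of $\pi_l(c_1,c_2)$ in $K_2$.

The map $f=\phi\circ\bar e$ preserves the relations of $\str B$. For $\alpha\in(O\cap S)^2$ the tuple $\bar e(\alpha)$ is loose, so the least support of $f(\alpha)$ contains one of its entries. If $f(\alpha)=f(\beta)$, then by Lemma~\ref{lem:support}(i) every such entry also occurs in $\bar e(\beta)$. The two groups share no point in the layer of $O$, and within a group only copies of the same point are identified. So an entry with $j\notin J$ forces $\alpha_1=\beta_1$, and an entry with $j\in J$ forces $\alpha_2=\beta_2$. By the choice of $i$ and $J$, this proves Step 1.

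\smallskip
\emph{Step 2. For distinct $p_0,p_1\in O$ there is a closed walk $p_0,p_1,\dots,p_m=p_0$ in which all consecutive pairs have the same type.}

Let $C=\cl(\{p_0,p_1\})$. Form a two-way infinite chain of copies $C_i=\cl(\{p_i,p_{i+1}\})$ of $C$, freely amalgamated over the sets $\cl(\{p_i\})$. Passing from $C_i$ to $C_{i+1}$ acts as a partial injection on slots. So a point lies either in an interval of at most $|C|$ charts or in all of them. Take a multiple $m>3|C|$ of $|C|!$, and factor by the shift by $m$. This shift fixes the points that lie in all charts. Each chart embeds into the quotient, and two charts meet there as their nearest representatives do in the chain. Pairwise intersecting intervals of length at most $|C|$ in $\mathbb Z/m$ have a common point, so the quotient is an atlas. Flag-completeness and homogeneity give the walk.

\smallskip
\emph{Step 3. If $\alpha,\beta\in O^2$ differ in both coordinates, some polymorphism that is regular on $O$ remembers $1$ at $\alpha$ and $2$ at $\beta$.}

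For arbitrary $\alpha,\beta\in O^2$, write $\alpha\to\beta$ if there is no such polymorphism. This relation is invariant under $\Aut(\str M)^2$. It is transitive, because a regular map that does not remember $2$ at $\beta$ remembers $1$ there. Suppose that $\alpha\to\beta$ for a pair differing in both coordinates. Apply Step 2 in each coordinate, and repeat the walks until they have the same length. By~\eqref{eq:twin}, we can replace the first point of each walk by a sibling without changing the type of the first step. Transitivity then gives $(p',q')\to(p,q)$ for siblings $p,p'$ and $q,q'$, contradicting Step 1.

\smallskip
\emph{Step 4. Interpolation.}
Let $\cat O$ be a set of orbits. By a \emph{pair} we mean two distinct points of $O^2$ for some $O\in\cat O$. Assume the following.
\begin{itemize}
\item[$(*)$] Given one pair that differs in the first coordinate and one that differs in the second, some polymorphism separates both, and also separates every pair that differs in both coordinates.
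\end{itemize}
Then every finite set of pairs is separated by a single polymorphism. For one pair we use a projection. Otherwise choose two of the pairs. By induction, take $g_1$ separating all but the second and $g_2$ separating all but the first. Take $f$ from $(*)$ for the images of the two chosen pairs under $(g_1,g_2)$. Then $f(g_1,g_2)$ separates all the pairs. So $(*)$ yields a polymorphism that is injective on $O^2$ for all $O\in\cat O$.

We check $(*)$ for $\cat O=\{O\}$. Let the pairs be $\{\alpha,\alpha'\}$ and $\{\beta,\beta'\}$. A projection works unless $\alpha_2=\alpha_2'$ and $\beta_1=\beta_1'$. In that case we can label the pairs so that $\alpha$ and $\beta$ differ in both coordinates, and Step 3 applies. Thus for every $O$ some polymorphism $g_O$ is injective on $O^2$.

Turn $g_O$ into a scheme by Lemma~\ref{lem:scheme}, and evaluate it with the two arguments in disjoint copies of a finite substructure. By Lemma~\ref{lem:support}, we may in this way assume that $g_O$ is regular on every orbit. Now let $\cat O$ consist of all orbits, and let the two pairs lie in $O^2$ and $(O')^2$. After possibly exchanging the arguments of $g_O$ and composing them with automorphisms, it remembers $2$ at a point of the second pair. It then witnesses $(*)$.
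\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:product}]
Let $\phi$ be a scheme obtained from the polymorphism of Lemma~\ref{lem:injective}. Let $Z$ consist of two copies of $\Q$, one after the other, with each element weighted by the rational it copies. Given values $v,w$, place $v$ in the first copy and $w$ in the second. This is an input for which all restrictions are admissible. Let $g(v,w)=\phi[v,w]$, as in Section~\ref{sec:outputnames}.

Suppose that $v$ and $w$ have the same type. By injectivity, the least support of $\phi(u(v),u(w))$ contains both $u(v)$ and $u(w)$, and these two points form its lowest layer. So the name $u(g(v,w))$ determines $u(v)$ and $u(w)$, which gives the inclusion for $\Pi$. The weight of the support is $u(v)$, so $g(v,w)$ has the ordered type of $v$.
\end{proof}

\end{document}
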